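\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{notation}[equation]{Notation}
\newtheorem{basicfacts}[equation]{Basic Facts}
\newtheorem{remark}[equation]{Remark}

\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\NN}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\sO}{\mathcal O}
\newcommand{\sL}{\mathcal L}
\newcommand{\sM}{\mathcal M}
\newcommand{\sN}{\mathcal N}
\newcommand{\sP}{\mathcal P}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\bc}{\mathbf c}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\Hom}{Hom}
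\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\coh}{coh}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\Hdim}{Hdim}

\title[Periods of division algebras]{Periods of division algebras and the\\
birational classification of Sklyanin algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14A22, 14E08, 14H52, 16E20, 16K40, 16S36, 16S38}
\keywords{Noncommutative projective geometry, Sklyanin algebras, function
skewfields, Ore extensions, unirationality}

\begin{document}

\begin{abstract}
The Sklyanin algebras $Q_n(E,\eta)$ are the basic elliptic examples of
noncommutative projective spaces. For $\eta$ of infinite order we classify them
birationally in every dimension: the function skewfield determines, and is
determined by, the triple $(n,E,n\eta)$. The pair $(E,n\eta)$ can still be
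recovered after any number of arbitrary Ore extensions. We also show that these
spaces are not unirational in the sense of Ore extensions: no Sklyanin algebra
embeds in a matrix ring over the quotient ring of an iterated Ore extension of
the ground field.

The proofs use an invariant defined for every division algebra. It is a subgroup
of the Jacobian of an auxiliary curve, and it can only grow under embeddings.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Algebras, homomorphisms and unadorned tensor products are over $\CC$, and
homomorphisms preserve the identity. We write $\Fr(R)$ for the quotient division
ring of an Ore domain $R$. For a noetherian $\NN$-graded domain $A$, let
$Q_{gr}(A)$ be its localisation at the nonzero homogeneous elements. The division
algebra $D(A)=Q_{gr}(A)_0$ is the \emph{function skewfield} of $A$, and graded
domains with isomorphic function skewfields are called \emph{birational}. An
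\emph{Ore tower} over a division algebra $D$ is a division algebra obtained from
$D$ by finitely many steps
\[
 \Delta\ \subset\ \Delta(x;\sigma,\delta)=\Fr\bigl(\Delta[x;\sigma,\delta]\bigr),
\]
where $\sigma$ is any automorphism of $\Delta$ and $\delta$ is any
$\sigma$-derivation. Ore towers play the part of purely transcendental
extensions. Those over $\CC$ include the Weyl skewfields and the quotient rings
of quantum tori and of quantum matrices.

Artin \cite{Ar} proposed to classify noncommutative projective surfaces by first
classifying their function skewfields. In any dimension such a programme needs
constructions of birational maps, and it needs obstructions to their existence.
For surfaces, constructions were given by Presotto and Van den Bergh \cite{PV}
and by Rogalski, Sierra and Stafford \cite{RSS}; the latter pass from a
noncommutative quadric to a Sklyanin plane by blowing up and down. Obstructions
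are scarcer, particularly obstructions to embeddings. Bell, Ingalls and Ramkumar
\cite{BIR} treat skewfields of differential operators on curves, and remark that
they know of no nontrivial results on embeddings from or into a Sklyanin
skewfield.

We give an obstruction that works in all dimensions and apply it to the Sklyanin
algebras $Q_n(E,\eta)$ of Odesskii and Feigin \cite{OF1}. Here $n\geq3$, $E$ is
an elliptic curve and $\eta\in E$. The algebra $Q_n(E,\eta)$ is the coordinate
ring of a noncommutative $\PP^{n-1}$; its definition is recalled in
Section~\ref{SKL}. \emph{Unless we say otherwise, $\eta$ and $\eta'$ have
infinite order.} Isomorphisms and isogenies of elliptic curves preserve the
origin. Our first result is the birational classification of these algebras.

\begin{theorem}[See Theorem~\ref{thm:class}]\label{ithm:class}
The algebras $Q_n(E,\eta)$ and $Q_m(E',\eta')$ are birational if and only if
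$n=m$ and there is an isomorphism $E\to E'$ taking $n\eta$ to $m\eta'$.
\end{theorem}

We therefore write $D_n(E,\tau)$ for the function skewfield of $Q_n(E,\eta)$,
where $\tau=n\eta$. We also show that $D_n(E,\tau)$ embeds in $D_m(E,\tau)$
exactly when $n\leq m$.

Since $Q_n(E,\eta)$ deforms a polynomial ring, one might expect $D_n(E,\tau)$ to
be at least unirational, that is, contained in an Ore tower over $\CC$. This
fails, however long the tower, and even if matrices are allowed.

\begin{theorem}[See Theorem~\ref{thm:unirat}]\label{ithm:unirat}
Let $\Delta$ be an Ore tower over $\CC$ and let $r\geq1$. Then neither
$D_n(E,\tau)$ nor $Q_n(E,\eta)$ embeds in $M_r(\Delta)$.
\end{theorem}

For example, a Sklyanin algebra has no faithful realisation by matrix
differential, difference or $q$-difference operators with rational coefficients,
in any number of variables. Theorem~\ref{thm:unirat} also covers quotient rings
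of enveloping algebras of finite dimensional Lie algebras, and of rings of
differential operators on smooth affine varieties.

Ore extensions cannot turn one elliptic structure into another either. This
gives a stable form of Theorem~\ref{ithm:class}.

\begin{theorem}[See Theorem~\ref{thm:stable}]\label{ithm:stable}
If $D_n(E,\tau)$ embeds in $M_r(\Delta)$, where $\Delta$ is an Ore tower over
$D_m(E',\tau')$, then there is an isogeny $f:E'\to E$ with $f(\tau')=r\tau$. If
some Ore tower over $D_n(E,\tau)$ is isomorphic to one over $D_m(E',\tau')$,
then $(E,\tau)\cong(E',\tau')$.
\end{theorem}

The invariant behind these results is as follows. Let $C$ be a smooth projective
curve with Jacobian $J$. For a division algebra $D$ we extend the scalars of $C$
to $D$ and form the Grothendieck group of coherent $\sO_C\otimes D$-modules. A
line bundle $L\in J$ is a \emph{period} of $D$ if $L\otimes D$ and
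$\sO_C\otimes D$ have the same class in this group. The periods form a subgroup
$\Pi_C(D)$ of $J$, which is zero when $D$ is commutative. We prove two facts
about it.

\begin{theorem}[See Theorems~\ref{thm:Ore} and~\ref{thm:periods}]
\label{ithm:periods}
\leavevmode
\begin{enumerate}
\item Let $A$ be a noetherian $\NN$-graded domain of finite global dimension,
with $A_0=\CC$ and $A_1\neq0$. Then every Ore tower over $D(A)$ has the same
periods as $D(A)$.
\item $\Pi_C(D_n(E,\tau))=\{f(\tau) : f\in\Hom(E,J)\}$.
\end{enumerate}
\end{theorem}

Part (1) requires no knowledge of the automorphisms that occur in the tower. At
each stage the Grothendieck group is generated by sheaves defined over $\CC$, so
all automorphisms act trivially on it. In part (2), the periods are produced by
a family of modules supported on the elliptic curve in a Sklyanin plane, and are
carried along a chain $D_3\subset D_4\subset\cdots$. An embedding into elliptic
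difference operators shows that there are no others.

Periods are an elliptic counterpart of the group
$\CC^\times\cap[D^\times,D^\times]$, which Alev and Dumas \cite{AD} used to
distinguish quantum skewfields. Testing a function field by what happens to an
invariant under extension of scalars is familiar from Amitsur's generic
splitting fields \cite{Am} and from universal triviality of zero-cycles
\cite{Vo}. The d\'evissage in Proposition~\ref{prop:graded} follows Quillen
\cite[\S6]{Qu}. The difference operators of Section~\ref{SKL} are those of
Odesskii and Feigin \cite[\S2.3]{Od}; see \cite{Ra} for their role in the theory
of surfaces. When $n=3$, Theorem~\ref{ithm:class} can also be approached through
Artin's prime divisors \cite{Ar}, and we claim no novelty for that case of it.

\begin{remark}
These results do not prove Artin's conjectural classification of surfaces, and
they do not cover the algebras $Q_{n,k}(E,\eta)$ with $k>1$. They do cover the
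smooth Van den Bergh quadrics. If such a quadric has associated automorphism the
translation by $a\in E$, then its function skewfield is $D_3(E,2a)$ by
\cite[Theorem~1.2]{RSS}. For points of finite order see
Corollary~\ref{cor:torsion}.
\end{remark}

\section{Curves over a division algebra}\label{CURVES}

Here we define periods and describe their behaviour under a discrete valuation.
Fix a smooth connected projective curve $C$ and put $J=\Pic^0(C)$. Rank and
determinant identify $K_0(C)$ with $\ZZ\oplus\Pic(C)$, and we regard $J$ as a
subgroup of $K_0(C)$ by means of $L\mapsto[L]-[\sO_C]$.

\begin{notation}
Let $R$ be a noetherian algebra. An object of $\coh(C,R)$ is a quasi-coherent
sheaf $M$ on $C$ with a right action of the algebra $R$ by $\sO_C$-linear maps,
such that $M(U)$ is finitely generated over $\sO(U)\otimes R$ for every affine
open $U$. The rings $\sO(U)\otimes R$ are noetherian by the Hilbert basis
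theorem, so $\coh(C,R)$ is a noetherian abelian category. Let $G(C,R)$ be its
Grothendieck group. Each object $M$ is the union of its coherent
$\sO_C$-subsheaves, so $M=FR$ for one such subsheaf $F$.
\end{notation}

\begin{definition}
For a division algebra $D$, let $\iota_D:K_0(C)\to G(C,D)$ be the map
$[F]\mapsto[F\otimes D]$. The group of \emph{periods} of $D$ is
\[
 \Pi_C(D)=J\cap\ker\iota_D .
\]
We call $D$ \emph{$C$-constant} if $\iota_D$ is surjective.
\end{definition}

\begin{lemma}\label{lem:mono}
Let $D$ and $\Delta$ be division algebras. If there is a homomorphism
$D\to M_r(\Delta)$, then $r\,\Pi_C(D)\subseteq\Pi_C(\Delta)$.
\end{lemma}

\begin{proof}
The homomorphism makes $V=\Delta^r$ a $(D,\Delta)$-bimodule. The functor
$-\otimes_DV:\coh(C,D)\to\coh(C,\Delta)$ is exact and sends $F\otimes D$ to
$(F\otimes\Delta)^{\oplus r}$.
\end{proof}

An automorphism $\sigma$ of $D$ acts on $G(C,D)$ by $[M]\mapsto[M^\sigma]$, where
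$M^\sigma$ is $M$ with the action $m\cdot d=m\sigma(d)$. As
$(F\otimes D)^\sigma\cong F\otimes D$,
\begin{equation}\label{eq:fix}
 \sigma\text{ fixes every element of the image of }\iota_D .
\end{equation}
If $\sigma$ is the restriction of an automorphism of $D'\supseteq D$, then the
map $G(C,D)\to G(C,D')$ given by extension of scalars is equivariant.

\begin{lemma}\label{lem:field}
Let $K\supseteq\CC$ be a field. Then $G(C,K)=\ZZ^2\oplus J(K)$, naturally in
$K$, and $\Pi_C(K)=0$. If $K=\CC(X)$ for a smooth projective variety $X$, then
$J(K)$ is the group of morphisms $X\to J$. In particular, $K$ is $C$-constant if
all such morphisms are constant.
\end{lemma}

\begin{proof}
We have $G(C,K)=K_0(C_K)=\ZZ\oplus\Pic(C_K)$, and a point of $C$ gives a
splitting $\Pic(C_K)=\ZZ\oplus J(K)$. The map $J(\CC)\to J(K)$ is injective.
Finally, a rational map from a smooth variety to an abelian variety is a
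morphism.
\end{proof}

Let $v:D^\times\to\ZZ$ be a surjective valuation that is trivial on $\CC$. Let
$R$ be its valuation ring and choose $t$ with $v(t)=1$. The nonzero one-sided
ideals of $R$ are the $t^iR=Rt^i$, so $R$ is noetherian. Put $\kappa=R/Rt$, and
let $\sigma$ be the automorphism of $\kappa$ induced by $d\mapsto tdt^{-1}$. A
\emph{lattice} in $M\in\coh(C,D)$ is an $\sO_C\otimes R$-submodule
$N\in\coh(C,R)$ with $ND=M$.

\begin{proposition}\label{prop:sp}
There is a homomorphism
\[
 G(C,D)\longrightarrow G(C,\kappa)/(1-\sigma)G(C,\kappa)
\]
that sends $[M]$ to the class of $N/Nt$, for every lattice $N$ in $M$.
\end{proposition}

\begin{proof}
Lattices exist: take $FR$, where $F$ is a coherent subsheaf with $FD=M$. Suppose
that $N,N'$ are lattices with $Nt\subseteq N'\subseteq N$, and put $T=N/N'$.
There is an exact sequence
\[
 0\to Nt/N't\to N'/N't\to N/Nt\to T\to0
\]
in $\coh(C,\kappa)$, and right multiplication by $t$ identifies $T^\sigma$ with
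$Nt/N't$. So $N$ and $N'$ give the same class modulo $(1-\sigma)G(C,\kappa)$.

For arbitrary lattices $N'\subseteq N$ we have $M=\bigcup_iN't^{-i}$, and so
$Nt^i\subseteq N'$ for large $i$. The lattices $N'+Nt^i$ then join $N$ to $N'$
by finitely many steps of the kind just considered. Any two lattices lie in
their sum, so the class is independent of the lattice.

Finally, let $0\to M'\to M\to M''\to0$ be exact and let $N$ be a lattice in $M$.
Then $N\cap M'$ and the image $N''$ of $N$ in $M''$ are lattices. Since $t$ acts
injectively on $N''$, the sequence $0\to N\cap M'\to N\to N''\to0$ stays exact
modulo $t$. This proves additivity.
\end{proof}

\section{Periods and Ore extensions}\label{ORE}

The aim of this section is part (1) of Theorem~\ref{ithm:periods}. We start with
a form of the Hilbert syzygy theorem, which will be applied both to coordinate
rings and to Rees rings.

\begin{proposition}\label{prop:graded}
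Let $A$ be a noetherian $\NN$-graded domain of finite global dimension. Assume
that $A_0=\Delta$ is a division algebra and that some $0\neq z\in A_1$ commutes
with $\Delta$. Put $Q=Q_{gr}(A)$ and $D=Q_0$. For a graded object $N$ of
$\coh(C,A)$ put $\overline N=(N\otimes_AQ)_0\in\coh(C,D)$.
\begin{enumerate}
\item The map $G(C,\Delta)\to G(C,D)$ is surjective.
\item Suppose that $\Delta=\CC$. Set $h_A(s)=\sum_j(\dim A_j)s^j$ and
$h_N(s)=\sum_j[N_j]s^j\in K_0(C)((s))$. Then $P(s)=h_N(s)/h_A(s)$ is a Laurent
polynomial, and $[\overline N]=\iota_D(P(1))$.
\end{enumerate}
\end{proposition}

\begin{proof}
Call a graded object \emph{induced} if it is a finite direct sum of objects
$F\otimes_\Delta A$, with $F\in\coh(C,\Delta)$ placed in a single degree. We
claim that induced objects generate the Grothendieck group of graded objects of
$\coh(C,A)$.

Each $A_j$ is finite dimensional over $\Delta$, as $A$ is noetherian. So a graded
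object $N$ has $N_j\in\coh(C,\Delta)$, and $N$ is a quotient of the induced
object $N_{\leq j}\otimes_\Delta A$ for large $j$. Hence $N$ has a resolution by
induced objects. The sections of an induced object over an affine open $U$ form
a free $A$-module. Thus a sufficiently high syzygy $N'$ has each $N'(U)$
projective over $A$. This module is graded and bounded below, and $A_0$ is a
division ring, so it is graded free. It follows that the natural $\sO_C$-linear
maps
\[
 (N'/N'A_{\geq1})_j\otimes_\Delta A\longrightarrow N'_{\leq j}A/N'_{<j}A
\]
are isomorphisms. So $N'$ has a finite filtration with induced factors, and the
claim follows.

The functor $N\mapsto\overline N$ is exact. Every $M\in\coh(C,D)$ has the form
$\overline N$: take $N=FA\subseteq M\otimes_DQ$, where $F$ is a coherent subsheaf
with $FD=M$. If $F\in\coh(C,\Delta)$ is placed in degree $j$, then
\[
 \overline{F\otimes_\Delta A}=F\otimes_\Delta z^{-j}D\cong F\otimes_\Delta D,
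\]
because $z$ commutes with $\Delta$. This proves (1). Both assertions of (2) are
additive in $N$, and they hold for $N=F\otimes A$, where $P(s)=[F]s^j$.
\end{proof}

\begin{proposition}\label{prop:step}
Let $\Delta$ be a division algebra and let $\Delta'=\Delta(x;\sigma,\delta)$. The
map $G(C,\Delta)\to G(C,\Delta')$ is surjective. Its kernel is contained in
$(1-\sigma)G(C,\Delta)$, with equality if $\delta=0$.
\end{proposition}

\begin{proof}
The Rees ring of $\Delta[x;\sigma,\delta]$ for the filtration by degree is
$A=\Delta[z][X;\sigma,z\delta]$, where $z$ is central and $X=xz$. It is a
noetherian domain of global dimension at most two, and $D(A)=\Delta'$. So
Proposition~\ref{prop:graded}(1) gives surjectivity.

The valuation $-\deg_x$ on $\Delta'$ has uniformiser $x^{-1}$. Its valuation
ring $R$ contains $\Delta$, which maps isomorphically onto the residue ring, and
conjugation by $x^{-1}$ induces $\sigma^{-1}$ there. For $M\in\coh(C,\Delta)$,
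the lattice $M\otimes_\Delta R$ in $M\otimes_\Delta\Delta'$ reduces to $M$. By
Proposition~\ref{prop:sp}, the quotient map
$G(C,\Delta)\to G(C,\Delta)/(1-\sigma)G(C,\Delta)$ therefore factors through
$G(C,\Delta')$. This gives the containment.

If $\delta=0$, then $m\otimes d\mapsto m\otimes xd$ is an isomorphism
$M^\sigma\otimes_\Delta\Delta'\to M\otimes_\Delta\Delta'$, which gives equality.
\end{proof}

\begin{theorem}\label{thm:Ore}
If $D$ is $C$-constant, then every Ore tower $\Delta$ over $D$ is $C$-constant
and satisfies $\Pi_C(\Delta)=\Pi_C(D)$. This applies, for every $C$, to $D=\CC$
and to $D=D(A)$, where $A$ is a noetherian $\NN$-graded domain of finite global
dimension with $A_0=\CC$ and $A_1\neq0$.
\end{theorem}

\begin{proof}
By \eqref{eq:fix}, every automorphism of a $C$-constant division algebra $D$
acts trivially on $G(C,D)$. So $G(C,D)\to G(C,D(x;\sigma,\delta))$ is an
isomorphism, by Proposition~\ref{prop:step}. Now use induction on the length of
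the tower. The last assertion follows from Proposition~\ref{prop:graded}(1).
\end{proof}

The same tools show that periods persist in an associated graded ring.

\begin{corollary}\label{cor:gr}
Let $R$ be an algebra with an exhaustive ascending $\NN$-filtration for which
$\gr R$ is a noetherian domain. Then
$\Pi_C(\Fr(R))\subseteq\Pi_C(\Fr(\gr R))$.
\end{corollary}

\begin{proof}
We may assume that $\gr R$ is not concentrated in degree zero. After rescaling,
$ab^{-1}\mapsto\deg b-\deg a$ is a surjective discrete valuation on $\Fr(R)$. In
the notation of Proposition~\ref{prop:sp}, we have $\kappa=D(\gr R)$ and
$Q_{gr}(\gr R)=\kappa[t^{\pm1};\sigma]$. So $\Fr(\gr R)=\kappa(t;\sigma)$, and
Proposition~\ref{prop:step} identifies the target of the map in
Proposition~\ref{prop:sp} with $G(C,\Fr(\gr R))$. That map sends
$[F\otimes\Fr(R)]$ to $[F\otimes\Fr(\gr R)]$.
\end{proof}

Over a base that is not $C$-constant, Ore extensions can create periods. The
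next result computes them in the case we need.

\begin{corollary}\label{cor:transl}
Let $X$ be an abelian variety, let $K=\CC(X)$, and let
$\Delta=K(x_1;\sigma_1)\cdots(x_l;\sigma_l)$. Suppose that each $\sigma_i$
preserves $K$ and acts on it as translation by a point $a_i\in X$. Then
\[
 \Pi_C(\Delta)=\sum_{i=1}^l\{f(a_i): f\in\Hom(X,J)\}.
\]
\end{corollary}

\begin{proof}
Proposition~\ref{prop:step}, equivariance and induction give
$G(C,\Delta)=G(C,K)/\sum_i(1-\sigma_i)G(C,K)$. Every morphism $X\to J$ is the
sum of a constant and a homomorphism. So, by Lemma~\ref{lem:field},
$G(C,K)=\ZZ^2\oplus J\oplus\Hom(X,J)$. Translation by $a$ fixes the first two
summands and sends $f\in\Hom(X,J)$ to $f+f(a)$. Hence $(1-\sigma_i)G(C,K)$ is
the subgroup $\{f(a_i): f\in\Hom(X,J)\}$ of $J$.
\end{proof}

\section{Sklyanin algebras and difference operators}\label{SKL}

We now place the function skewfield of $Q_n(E,\eta)$ between two division
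algebras whose periods are accessible: that of a Sklyanin plane, and one of the
kind in Corollary~\ref{cor:transl}. We use the description of $Q_n(E,\eta)$ by
symmetric theta functions from \cite[\S2.1]{Od}.

\begin{notation}\label{not:theta}
Write $E=\CC/\Lambda$ with $\Lambda=\ZZ+\ZZ\omega$. Lift $\eta$ to $\CC$ and put
$\tau=n\eta$. Let $\Theta_{n,c}$ be the $n$-dimensional space of entire
functions satisfying
\begin{equation}\label{eq:quasi}
 f(z+1)=f(z),\qquad f(z+\omega)=(-1)^ne^{-2\pi i(nz-c)}f(z).
\end{equation}
Fix $0\neq\theta\in\Theta_{1,0}$. Its zeros are simple and are the points of
$\Lambda$. Put $\zeta(z)=\theta(z-\tau)/\theta(z)$, so that
$\zeta(z+1)=\zeta(z)$ and $\zeta(z+\omega)=e^{2\pi i\tau}\zeta(z)$.

For $0\leq m\leq m'$, let $V_{m,m'}$ be the space of symmetric entire functions
of $m'-m$ variables that satisfy \eqref{eq:quasi} in each variable, with
$c=(m+m'-1)\tau$. For symmetric functions $F$ and $G$ of $a$ and $b$ variables
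set
\begin{equation}\label{eq:shuffle}
 (F\star G)(z_1,\dots,z_{a+b})=\sum_{I\sqcup I'=\{1,\dots,a+b\},\ |I|=a}
 F(z_I)\,G(z_{I'})\prod_{i\in I,\ j\in I'}\zeta(z_i-z_j).
\end{equation}
Let $F\in V_{m,m'}$ and $G\in V_{m',m''}$. The factors $\zeta$ change $c$ by
$b\tau$ for a variable in $I$, and by $-a\tau$ for a variable in $I'$. So
\emph{each individual term} of \eqref{eq:shuffle} has the quasi-periodicity that
defines $V_{m,m''}$. The simple poles cancel in the symmetric sum, and hence
$F\star G\in V_{m,m''}$.

The map $F\mapsto F^{(m)}=F(z_1-2m\eta,\dots,z_a-2m\eta)$ identifies $V_{0,a}$
with $V_{m,m+a}$. The \emph{Sklyanin algebra} is
$Q_n(E,\eta)=\bigoplus_{a\geq0}V_{0,a}$, with product $F*G=F\star G^{(a)}$ for
$F$ of degree $a$. Thus
\begin{equation}\label{eq:shift}
 F^{(m)}\star G^{(m+a)}=(F*G)^{(m)} .
\end{equation}
\end{notation}

\begin{basicfacts}\label{facts}
By construction, $Q_n(E,\eta)$ has Hilbert series $(1-s)^{-n}$. As $\eta$ has
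infinite order, it is generated in degree one and is defined by $\binom n2$
quadratic relations \cite{OF1}, \cite[\S\S2.2, 2.6]{Od}. It is a noetherian
domain and is Artin--Schelter regular of global dimension $n$ \cite{TV}; see
\cite{CKS} for a comparison of the definitions. For $n=3$ it is the usual
three-dimensional Sklyanin algebra of \cite{ATV1}.
\end{basicfacts}

A function skewfield does not depend on how the spaces $V_{m,m+a}$ are
identified as $m$ varies. This principle, familiar from the use of
$\ZZ$-algebras in \cite{PV}, takes the following form.

\begin{lemma}\label{lem:Z}
Let $A$ be a noetherian $\NN$-graded domain and $\Delta$ a division algebra.
Suppose that we have injective linear maps $\psi_{m,m'}:A_{m'-m}\to\Delta$, for
$0\leq m\leq m'$, with $\psi_{m,m'}(a)\psi_{m',m''}(b)=\psi_{m,m''}(ab)$. Then
\[
 ab^{-1}\mapsto\psi_{0,d}(a)\psi_{0,d}(b)^{-1}\qquad(a,b\in A_d,\ b\neq0)
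\]
is an embedding of $D(A)$ in $\Delta$.
\end{lemma}

\begin{proof}
The right hand side is unchanged when $(a,b)$ is replaced by $(ac,bc)$, with $c$
nonzero and homogeneous. By the Ore condition the map is therefore well defined.
Any two nonzero elements of $D(A)$ can be written as $ab^{-1},a'b^{-1}$, which
gives additivity. They can also be written as $ab^{-1},bc^{-1}$, which gives
multiplicativity.
\end{proof}

\begin{proposition}\label{prop:chain}
Up to isomorphism, the function skewfield $D_n(E,\tau)$ of $Q_n(E,\eta)$ depends
only on $n$ and the isomorphism class of the pair $(E,\tau)$, where
$\tau=n\eta\in E$. Moreover, $D_n(E,\tau)$ embeds in $D_{n+1}(E,\tau)$.
\end{proposition}

\begin{proof}
Let $A$ and $A'$ be Sklyanin algebras, with spaces $V_{m,m'}$ and $V'_{m,m'}$.
Suppose that we have linear injections $V_{m,m'}\to V'_{m,m'}$ compatible with
$\star$. By \eqref{eq:shift}, they correspond to multiplicative maps
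$\chi_{m,m'}:A_{m'-m}\to A'_{m'-m}$. Choose $0\neq q\in A'_1$ and apply
Lemma~\ref{lem:Z} to $\psi_{m,m'}(a)=q^m\chi_{m,m'}(a)q^{-m'}$. This gives an
embedding $D(A)\to D(A')$, which is surjective if the $\chi_{m,m'}$ are.

The spaces $V_{m,m'}$ and the product $\star$ can be described intrinsically. We
have $V_{m,m'}=S^{m'-m}H^0(E,\sL\otimes\sN^{m+m'-1})$, where $\sL$ has degree $n$
and $\sN\cong\sO_E((\tau)-(0))$. The kernel $\zeta(z-w)$ is a rational section of
$\sN\boxtimes\sN^{-1}$ with divisor $\{z-w=\tau\}-\{z=w\}$, and this determines
it up to a scalar. Multiplying $\zeta$ by $\lambda$ is compensated by
multiplying functions of $a$ variables by $\lambda^{a(a-1)/2}$. Translations of
$E$ preserve the isomorphism class of $\sN$ and the above divisor, and they act
transitively on line bundles of degree $n$. So the system $(V_{m,m'},\star)$ is
determined up to isomorphism by $(n,E,\tau)$. This proves the first assertion.

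For the second, use the same $\tau\in\CC$ for $n$ and for $n+1$. The maps
$F\mapsto F\cdot\prod_i\theta(z_i)$ are then injections from the spaces
$V_{m,m'}$ for $n$ to those for $n+1$, and they are compatible with
\eqref{eq:shuffle}.
\end{proof}

We next recall the difference operators of \cite[Proposition~6]{Od}, in a form
that displays their kernel. Fix $p\geq1$. Let $\sM$ be the field of meromorphic
functions of $u_1,\dots,u_p$, and let $T_\alpha$ be the automorphism that
replaces $u_\alpha$ by $u_\alpha+\tau$. In the domain
$\mathbb B=\sM[T_1^{\pm1},\dots,T_p^{\pm1}]$ put
\[
 y_\alpha=\Bigl(\prod_{\gamma\neq\alpha}\theta(u_\alpha-u_\gamma)^{-1}\Bigr)T_\alpha .
\]
For $\alpha\neq\beta$, direct multiplication gives
\begin{equation}\label{eq:exch}
 \zeta(u_\alpha-u_\beta)^{-1}y_\alpha y_\beta=
 \frac{1}{\theta(u_\alpha-u_\beta-\tau)\,\theta(u_\beta-u_\alpha-\tau)
 \prod_{\gamma\neq\alpha,\beta}\theta(u_\alpha-u_\gamma)\theta(u_\beta-u_\gamma)}
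 \,T_\alpha T_\beta ,
\end{equation}
which is symmetric in $\alpha$ and $\beta$.

Let $\ba=(a_1,\dots,a_p)\in\NN^p$ and $a=|\ba|=\sum a_\alpha$. Let $z(\ba)$ be
the set of the $a$ expressions $u_\alpha+l\tau$ with $0\leq l<a_\alpha$. For
fixed $\alpha$ we call these a \emph{string}. Choose a word
$\alpha_1\cdots\alpha_a$ in which each letter $\alpha$ occurs $a_\alpha$ times.
It orders $z(\ba)$ by $z_i=u_{\alpha_i}+\#\{j<i:\alpha_j=\alpha_i\}\tau$. Put
\[
 Y_\ba=\Bigl(\prod_{i<j}\zeta(z_i-z_j)^{-1}\Bigr)y_{\alpha_1}\cdots y_{\alpha_a}
 \ \in\ \sM^\times\, T_1^{a_1}\cdots T_p^{a_p}.
\]
Two members of one string contribute a factor $\zeta(-l\tau)^{-1}$ with
$l\geq1$, which is finite and nonzero because $\tau$ has infinite order. By
\eqref{eq:exch}, $Y_\ba$ is unchanged when two adjacent distinct letters are
interchanged, so it does not depend on the word. Concatenating words gives
\begin{equation}\label{eq:YY}
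 Y_\bb Y_\bc=\Bigl(\prod_{z\in z(\bb),\ w\in z(\bb+\bc)\smallsetminus z(\bb)}
 \zeta(z-w)\Bigr)Y_{\bb+\bc}.
\end{equation}
For a symmetric entire function $F$ of $a$ variables define
\[
 \phi(F)=\sum_{|\ba|=a}F(z(\ba))\,Y_\ba\ \in\ \mathbb B .
\]

\begin{lemma}\label{lem:phi}
For $F\in V_{m,m'}$ and $G\in V_{m',m''}$ we have
$\phi(F\star G)=\phi(F)\phi(G)$. If $p$ is sufficiently large, then $\phi$ is
injective on all the spaces $V_{m,m'}$ simultaneously.
\end{lemma}

\begin{proof}
Evaluate \eqref{eq:shuffle} at $z(\ba)$. For general $u$ the members of $z(\ba)$
are distinct modulo $\Lambda$, so every term is finite. If $u_\alpha+(l+1)\tau$
is indexed by $I$ and $u_\alpha+l\tau$ by $I'$, then the term contains the factor
$\zeta(\tau)=0$. So the only terms that survive have $z_I=z(\bb)$ for some
$\bb\leq\ba$. Comparison with \eqref{eq:YY} proves the first assertion.

Put $A=Q_n(E,\eta)$, and let $I_p$ be spanned by the homogeneous $F\in A$ with
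$F(z(\ba))=0$ for all $\ba\in\NN^p$ such that $|\ba|=\deg F$. Translating all the
$u_\alpha$ together shows that, for any $m$, we have $F\in I_p$ if and only if
$\phi(F^{(m)})=0$. Since $\mathbb B$ is a domain, the first assertion and
\eqref{eq:shift} show that $I_p$ is an ideal and that $A/I_p$ is a domain.

Taking $a_{p+1}=0$ shows that $I_{p+1}\subseteq I_p$. Taking
$\ba=(1,\dots,1,0,\dots,0)$ shows that $I_p$ is zero in degrees at most $p$, so
$\bigcap_pI_p=0$. Passing to a proper factor of a domain lowers
Gelfand--Kirillov dimension by at least one \cite[Proposition~3.15]{KL}. As $A$
has Gelfand--Kirillov dimension $n$, the chain $(I_p)$ is eventually constant.
Hence $I_p=0$ for large $p$.
\end{proof}

The coefficients of these operators are theta functions. On passing to the
function skewfield they can be replaced by elliptic functions. Let
$e_1,\dots,e_p$ be the standard basis of $\ZZ^p$.

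\begin{proposition}\label{prop:diff}
For some $p\geq2$, the skewfield $D_n(E,\tau)$ embeds in a division algebra
\[
 K(x_1;\sigma_1)\cdots(x_{p-1};\sigma_{p-1}),\qquad K=\CC(E^p),
\]
in which $\sigma_\alpha$ preserves $K$ and acts on it as translation by
$\tau(e_\alpha-e_p)$.
\end{proposition}

\begin{proof}
Choose $p\geq2$ as in Lemma~\ref{lem:phi}, and regard $K$ as the subfield of
$\Lambda^p$-periodic functions in $\sM$. For $m\geq0$ and $|\ba|=a$, choose
$0\neq f\in\Theta_{n,(2m+a-1)\tau}$ and put
\[
 H_{m,\ba}=K\cdot\Bigl(\prod_{z\in z(\ba)}f(z)\Bigr)Y_\ba\ \subset\ \mathbb B .
\]
This is a one-dimensional $K$-space on either side, and its nonzero elements are
units of $\mathbb B$. A ratio of two functions with the same quasi-periodicity
is periodic. So $H_{m,\ba}$ does not depend on $f$, and
$\phi(V_{m,m+a})\subseteq\sum_{|\ba|=a}H_{m,\ba}$. For the same reason,
\eqref{eq:YY} and the quasi-periodicity of the individual terms of
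\eqref{eq:shuffle} give
\begin{equation}\label{eq:HH}
 H_{m,\bb}\,H_{m+|\bb|,\bc}=H_{m,\bb+\bc}.
\end{equation}

Choose $0\neq w_m\in H_{m,e_p}$ and put $W_m=w_0\cdots w_{m-1}$, with $W_0=1$. By
\eqref{eq:HH},
\[
 W_mH_{m,\ba}=H_{0,\,me_p+\ba}=H_{0,\ba}\,w_a\cdots w_{a+m-1}.
\]
Therefore $H_\ba:=W_mH_{m,\ba}W_{m+a}^{-1}=H_{0,\ba}W_a^{-1}$ does not depend on
$m$. It follows that $H_\bb H_\bc=H_{\bb+\bc}$, and clearly $H_{e_p}=K$.

For $\alpha<p$ choose $0\neq x_\alpha\in H_{e_\alpha}$. Then
$x_\alpha\in\sM^\times T_\alpha T_p^{-1}$, so conjugation by $x_\alpha$ acts on
$K$ as translation by $\tau(e_\alpha-e_p)$, and the ordered monomials in the
$x_\alpha$ are linearly independent over $K$. Also
$x_\alpha x_\beta\in K^\times x_\beta x_\alpha$, since both products span
$H_{e_\alpha+e_\beta}$. Thus $R=\sum_\ba H_\ba$ is an iterated skew polynomial
ring $K[x_1;\sigma_1]\cdots[x_{p-1};\sigma_{p-1}]$ of the required kind. By
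Lemma~\ref{lem:phi} and \eqref{eq:shift}, the maps
\[
 \psi_{m,m'}(F)=W_m\,\phi(F^{(m)})\,W_{m'}^{-1}\ \in\ R
\]
satisfy the hypotheses of Lemma~\ref{lem:Z} with $\Delta=\Fr(R)$.
\end{proof}

\section{Recovering the invariants I: The curve and the translation}
\label{PERIODS}

Section~\ref{SKL} bounds the periods of $D_n(E,\tau)$ from above. In this
section we show that the bound is already attained by a Sklyanin plane.

For a line bundle $\sL$ on $E$ and an automorphism $\sigma$, put
$\sL_j=\sL\otimes\sigma^*\sL\otimes\cdots\otimes(\sigma^{j-1})^*\sL$. The
twisted homogeneous coordinate ring is
$B(E,\sL,\sigma)=\bigoplus_{j\geq0}H^0(E,\sL_j)$, with product
$a\cdot b=a\otimes(\sigma^j)^*b$ for $a$ of degree $j$. We will use the
classical fact \cite{Mu} that
\begin{equation}\label{eq:mult}
 H^0(E,\sL')\otimes H^0(E,\sL'')\to H^0(E,\sL'\otimes\sL'')
 \quad\text{is surjective if }\deg\sL',\ \deg\sL''\geq3 .
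\end{equation}
In the next result $\eta$ may have finite order.

\begin{proposition}\label{prop:plane}
Let $A$ be a noetherian $\NN$-graded domain of finite global dimension with
Hilbert series $(1-s)^{-3}$. Suppose that there is a graded surjection
$A\to B=B(E,\sL,\sigma)$, where $\deg\sL=3$ and $\sigma$ is translation by a
point $\eta\in E$. Then $f(3\eta)\in\Pi_C(D(A))$ for every $f\in\Hom(E,J)$.
\end{proposition}

\begin{proof}
Let $\rho$ and $\pi$ be the projections of $E\times C$ to $E$ and $C$. Pull back
a Poincar\'e bundle along $f\times1$ and twist it by a line bundle from $E$. In
this way we obtain a line bundle $\sP$ on $E\times C$ whose restriction to
$\{x\}\times C$ is $f(x)$, and which has degree $3$ on the fibres of $\pi$. The
functor $R\pi_*(\sP\otimes\rho^*(-))$ induces a homomorphism
\[
 \Phi:K_0(E)\to K_0(C),\qquad \Phi[\sO_x]=[f(x)]\quad\text{for }x\in E.
\]

Consider the graded $\sO_C\otimes B$-module
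\[
 N=\bigoplus_{j\geq0}\pi_*(\sP\otimes\rho^*\sL_j).
\]
The line bundles $\sP\otimes\rho^*\sL_j$ have degree at least $3$ on the fibres
of $\pi$. So their higher direct images vanish, $[N_j]=\Phi[\sL_j]$, and the
formation of $N_j$ commutes with restriction to points of $C$. By
\eqref{eq:mult} and Nakayama's lemma, $N$ is generated by $N_0$. Hence $N$ is a
graded object of $\coh(C,A)$. Comparing Hilbert series shows that $A\to B$ has a
nonzero kernel. This kernel annihilates $N$, so $\overline N=0$.

In $K_0(E)$, the class $[\sL_{j+2}]-2[\sL_{j+1}]+[\sL_j]$ has rank zero and
determinant
\[
 (\sigma^{j+1})^*\sL\otimes(\sigma^j)^*\sL^{-1}\cong\sO_E((0)-(3\eta)).
\]
It is therefore the difference $[\sO_0]-[\sO_{3\eta}]$ of the classes of two
skyscraper sheaves. So the coefficients of $(1-s)^2h_N(s)$ are eventually equal
to $c=[\sO_C]-[f(3\eta)]$, and the polynomial $(1-s)^3h_N(s)$ takes the value
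$c$ at $s=1$. Proposition~\ref{prop:graded}(2) now gives
$\iota_{D(A)}(c)=[\overline N]=0$.
\end{proof}

\begin{theorem}\label{thm:periods}
For every curve $C$, the skewfield $D_n(E,\tau)$ is $C$-constant and
\[
 \Pi_C(D_n(E,\tau))=\{f(\tau): f\in\Hom(E,J)\}.
\]
\end{theorem}

\begin{proof}
The first assertion follows from Basic Facts~\ref{facts} and
Theorem~\ref{thm:Ore}. The inclusion $\subseteq$ follows from
Proposition~\ref{prop:diff}, Corollary~\ref{cor:transl} and
Lemma~\ref{lem:mono}.

By Proposition~\ref{prop:chain} and Lemma~\ref{lem:mono}, it suffices to prove
the reverse inclusion for $A=Q_3(E,\eta)$, where $3\eta=\tau$. Take $p=1$ in
Section~\ref{SKL}, and let $S$ be the operator that replaces $u_1$ by
$u_1-2\eta$. By the first assertion of Lemma~\ref{lem:phi},
$F\mapsto\phi(F)S^{\deg F}$ is multiplicative on homogeneous elements of $A$. It
sends $F\in A_1=\Theta_{3,0}$ to $F(u_1)T_1S$, and $T_1S$ is translation by
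$\tau-2\eta=\eta$. As $A$ is generated in degree one, \eqref{eq:mult} shows that
we obtain a surjection onto $B(E,\sL,\sigma)$, with $\deg\sL=3$ and $\sigma$
translation by $\eta$. Now apply Proposition~\ref{prop:plane}.
\end{proof}

\section{Recovering the invariants II: The dimension}\label{DIM}

Periods do not detect $n$. We recover it from the Hochschild dimension
$\Hdim D=\pd_{D^e}D$, where $D^e=D^{\op}\otimes D$. The arguments are of the kind
used by Yekutieli and Zhang \cite{YZ}; see also \cite{LT}, which treats $n=3,4$.
We include them since we need every $n$.

\begin{lemma}\label{lem:dim}
If $A$ is a noetherian Artin--Schelter regular domain of global dimension $n$
with $A_1\neq0$, then $\Hdim D(A)=n-1$.
\end{lemma}

\begin{proof}
Put $Q=Q_{gr}(A)$ and $D=Q_0$. Regard $M=Q_{\geq0}$ as a graded right
$D^{\op}\otimes A$-module. It is bounded below and $D$ is a division ring, so it
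has a minimal graded free resolution, whose $i$th term is generated by
$\Tor_i^A(M,\CC)$. By regularity, $\Tor^A_n(M,\CC)$ is a shift of
$\Hom_A(\CC,M)=0$. The resolution therefore has length at most $n-1$. Applying
$(-\otimes_AQ)_0$ gives a free $D^e$-resolution of $D$, so $\Hdim D\leq n-1$.

By \cite[Lemma~1.2]{RRZ}, $A$ has a finite resolution by finitely generated
projective $A^e$-modules, and $\Ext^n_{A^e}(A,A^e)$ is the bimodule $A$ twisted
by a graded automorphism. Localising gives $\Ext^n_{Q^e}(Q,Q^e)\neq0$. For
$0\neq z\in A_1$, the ring $Q$ is a skew Laurent ring in $z$ over $D$. So there
is an exact sequence of bimodules
\[
 0\to Q\otimes_DQ\xrightarrow{\ \partial\ }Q\otimes_DQ\to Q\to0,\qquad
 \partial(a\otimes b)=az\otimes z^{-1}b-a\otimes b .
\]
The bimodule $Q\otimes_DQ$ is induced from $D$ along the flat extension
$D^e\subset Q^e$. Hence $n\leq\pd_{Q^e}Q\leq\Hdim D+1$.
\end{proof}

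\begin{lemma}\label{lem:dimmono}
Let $D$ and $\Delta$ be division algebras with $\Hdim D<\infty$. If $D$ embeds in
$M_r(\Delta)$, then $\Hdim D\leq\Hdim\Delta$.
\end{lemma}

\begin{proof}
Put $d=\Hdim D$, $R=D^e$ and $R'=D^{\op}\otimes M_r(\Delta)$. Then $R'$ is free
over $R$ on each side. As $\Ext^d_R(D,-)$ is nonzero and right exact, there is a
free module $F$ with $\Ext^d_R(D,F)\neq0$. The free $R$-module $F\otimes_RR'$
has a summand isomorphic to $F$, so
\[
 \Ext^d_{R'}(D\otimes_RR',F\otimes_RR')=\Ext^d_R(D,F\otimes_RR')\neq0 .
\]
Thus $R'$, and hence $D^{\op}\otimes\Delta$, has right global dimension at least
$d$. On the other hand, tensoring a $(D,\Delta)$-bimodule over $\Delta$ with a
projective $\Delta^e$-resolution of $\Delta$ gives a projective resolution of
that bimodule. So this global dimension is at most $\Hdim\Delta$.
\end{proof}

\section{Birational classification and unirationality}\label{MAIN}

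We can now prove the theorems from the introduction. When the auxiliary curve is
$E$ itself we identify $J$ with $E$, so that Theorem~\ref{thm:periods} gives
\begin{equation}\label{eq:tau}
 \tau\in\Pi_E(D_n(E,\tau)).
\end{equation}

\begin{theorem}\label{thm:stable}
Let $D=D_n(E,\tau)$ and $D'=D_m(E',\tau')$.
\begin{enumerate}
\item If $D$ embeds in $M_r(\Delta)$ for some Ore tower $\Delta$ over $D'$, then
there is an isogeny $f:E'\to E$ with $f(\tau')=r\tau$.
\item If each of $D$ and $D'$ embeds in an Ore tower over the other, then
$(E,\tau)\cong(E',\tau')$. In particular this holds if an Ore tower over $D$ is
isomorphic to one over $D'$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) By \eqref{eq:tau} and Lemma~\ref{lem:mono}, $r\tau\in\Pi_E(\Delta)$. By
Theorems~\ref{thm:Ore} and~\ref{thm:periods},
\[
 \Pi_E(\Delta)=\Pi_E(D')=\{f(\tau'):f\in\Hom(E',E)\}.
\]
So $r\tau=f(\tau')$ for some $f$, and $f\neq0$ since $\tau$ has infinite order.

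(2) By (1) there are isogenies $f$ and $f'$ with $f(\tau')=\tau$ and
$f'(\tau)=\tau'$. Then $ff'-1$ kills $\tau$. A nonzero endomorphism of $E$ has
finite kernel, so $ff'=1$. Likewise $f'f=1$.
\end{proof}

\begin{theorem}\label{thm:class}
\leavevmode
\begin{enumerate}
\item $D_n(E,\tau)\cong D_m(E',\tau')$ if and only if $n=m$ and
$(E,\tau)\cong(E',\tau')$.
\item $D_n(E,\tau)$ embeds in $D_m(E,\tau)$ if and only if $n\leq m$.
\end{enumerate}
\end{theorem}

\begin{proof}
In both parts the condition is sufficient by Proposition~\ref{prop:chain}. By
Basic Facts~\ref{facts} and Lemma~\ref{lem:dim}, $\Hdim D_n(E,\tau)=n-1$.
Necessity then follows from Theorem~\ref{thm:stable}(2) in part (1), and from
Lemma~\ref{lem:dimmono} in part (2).
\end{proof}

\begin{theorem}\label{thm:unirat}
Let $\Delta$ be one of the following division algebras:
\begin{enumerate}
\item an Ore tower over $\CC(X)$, where $X$ is a smooth projective variety,
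possibly a point, with no nonconstant morphism to $E$;
\item $\Fr(R)$, where $R$ has an exhaustive ascending $\NN$-filtration such that
$\gr R$ is a noetherian domain and $\Fr(\gr R)$ is either commutative or as in
\textup{(1)}.
\end{enumerate}
Then, for every $r\geq1$, neither $D_n(E,\tau)$ nor $Q_n(E,\eta)$ embeds in
$M_r(\Delta)$.
\end{theorem}

\begin{proof}
In case (1), $\Pi_E(\Delta)=0$ by Lemma~\ref{lem:field} and
Theorem~\ref{thm:Ore}. The same then holds in case (2), by
Corollary~\ref{cor:gr} and Lemma~\ref{lem:field}. If $D_n(E,\tau)$ embedded in
$M_r(\Delta)$, then \eqref{eq:tau} and Lemma~\ref{lem:mono} would give
$r\tau=0$, which is false.

Now suppose that $A=Q_n(E,\eta)$ embeds in $M_r(\Delta)$. The
$(A,\Delta)$-bimodule $\Delta^r$ has finite length, and a product of the left
annihilators of its composition factors is zero. As $A$ is a domain, some
composition factor $W$ is faithful. By the Ore condition, the $A$-torsion
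elements of $W$ form a sub-bimodule. It is not all of $W$: otherwise a single
nonzero element of $A$ would kill a $\Delta$-basis of $W$, and hence $W$ itself.
So it is zero. Each nonzero element of $A$ therefore acts injectively, and hence
bijectively, on the finite dimensional $\Delta$-space $W$. Thus $\Fr(A)$ embeds
in a matrix ring over $\Delta$. Since $D_n(E,n\eta)\subset\Fr(A)$, this
contradicts the first paragraph.
\end{proof}

Proposition~\ref{prop:diff} shows that the condition on $X$ in (1) cannot be
omitted.

Finally, the obstruction also applies to some division algebras that are finite
over their centres. Let $S$ be a three-dimensional Sklyanin algebra attached to
a smooth elliptic curve $E$ and the translation $\sigma$ by a point $\eta$ of
finite order. By \cite{ATV1,ATV2}, $S$ satisfies the hypotheses of
Proposition~\ref{prop:plane} and is a finite module over its centre.

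\begin{corollary}\label{cor:torsion}
If $3\eta\neq0$, then $D(S)$ embeds in no Ore tower over $\CC$.
\end{corollary}

\begin{proof}
By Proposition~\ref{prop:plane}, $3\eta\in\Pi_E(D(S))$. An Ore tower over $\CC$
has no nonzero periods, by Theorem~\ref{thm:Ore}. Apply Lemma~\ref{lem:mono}
with $r=1$.
\end{proof}

\end{document}
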